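\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}[thm]{Question}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Br}{Br}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Gam}{\Gamma}
\newcommand{\gam}{\gamma}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}

\title[Periodic circles in positive characteristic]{Periodic Circles and Arithmeticity in Positive Characteristic}
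\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a local field of characteristic $p>0$ and $\Gam$ a lattice in $\PGL_2(K)$. A circle is a M\"obius image of the projective line over a proper closed subfield. We prove that if $\Gam$ has infinitely many orbits of maximal periodic circles of one degree, then $\Gam$ is arithmetic. The lattice need not be finitely generated, the subfield may vary with the circle, and inseparable extensions and $p=2$ are allowed. We show by example that the restriction on the degree is necessary. For odd $p$ we obtain a characterization: $\Gam$ is arithmetic exactly when it has infinitely many orbits of periodic circles over $K^p$. The proof combines an equidistribution theorem with a superrigidity theorem.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $K$ is a local field of characteristic $p>0$ and $G=\PGL_2(K)$. Closed subfields of $K$ are understood to be infinite, so they have finite index. For a closed subfield $F\neq K$, an \emph{$F$-circle} is a set $g\bP^1(F)\subset\bP^1(K)$ with $g\in G$, and its \emph{degree} is $[K:F]$. Given a lattice $\Gam<G$, the circle is \emph{periodic} if $\Gam$ meets $g\PGL_2(F)g^{-1}$ in a lattice. A periodic circle is \emph{maximal} if no other periodic circle contains it. For $\mathbb{R}\subset\mathbb{C}$, the same definitions describe the geodesic surfaces of finite area in a hyperbolic $3$-orbifold. We prove:

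\begin{thm}\label{thm:main}
Let $\Gam$ be a lattice in $\PGL_2(K)$. If there are infinitely many $\Gam$-orbits of maximal periodic circles of the same degree, then $\Gam$ is arithmetic.
\end{thm}

For real hyperbolic lattices, the corresponding criterion is due to Bader, Fisher, Miller and Stover \cite{BFMS} and, for closed $3$-manifolds, to Margulis and Mohammadi \cite{MM}. It was extended to complex hyperbolic lattices in \cite{BFMS2,BU}, to hypersurfaces in analytic negative curvature in \cite{FFL}, and to manifolds with Fuchsian ends in \cite{Miller}. See \cite{Maldague} for recent progress on the associated superrigidity problem. All of this work is in characteristic zero. In characteristic $p$, Lubotzky constructed both uniform and nonuniform nonarithmetic lattices in rank one \cite{Lub}. The commensurator criterion of Margulis is available there \cite{Margulis,Lifschitz}, but as far as we know the criterion by closed orbits had not been established for any group.

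Three features of the problem have no counterpart for hyperbolic manifolds. Nonuniform lattices are infinitely generated, and a trace field need not be a global field or even finitely generated. The extension $K/F$ may be inseparable. Finally, $K$ has uncountably many closed subfields of each degree greater than $1$, so the circles in Theorem \ref{thm:main} need not be orbits of any one group. The last feature changes the answer: without a bound on the degree, the criterion is false.

\begin{thm}\label{thm:example}
Let $q$ be the order of the residue field of $K$. There is a nonarithmetic lattice in $\PGL_2(K)$ that has, for every prime $\ell$, at least $q^{\ell-2}$ orbits of maximal periodic circles of degree $\ell$.
\end{thm}

On the other hand, inseparability supplies every arithmetic lattice with circles when $p$ is odd, and the criterion becomes a characterization.

\begin{cor}\label{cor:frob}
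Suppose that $p$ is odd. A lattice in $\PGL_2(K)$ is arithmetic if and only if it has infinitely many orbits of periodic $K^p$-circles.
\end{cor}

The proof of Theorem \ref{thm:main} has two parts. The first is dynamical. Write $G_F=\PGL_2(F)$, let $G_F^+$ be the image of $\SL_2(F)$ in $G_F$, and put $G^+=G_K^+$.

\begin{thm}\label{thm:equi}
Let $\Gam<G$ be a lattice and let $C_i=g_i\bP^1(F_i)$ be maximal periodic circles of the same degree, lying in distinct $\Gam$-orbits. Let $\mu_i$ be a $G_{F_i}^+$-invariant probability measure on $\Gam\bs\Gam g_iG_{F_i}$. Then every weak-$*$ limit of the $\mu_i$ is a $G^+$-invariant probability measure.
\end{thm}

In characteristic zero one would quote Ratner \cite{Ratner}, Dani--Margulis \cite{DM} and Mozes--Shah \cite{MS}. For measure classification under semisimple groups in positive characteristic, see Einsiedler--Ghosh \cite{EG} and Mohammadi--Salehi Golsefidy \cite{MSG}. We give a direct proof of the classification that we need, by Ratner's shearing argument (compare \cite{Einsiedler}). We then adapt the linearization method of \cite{DM,MS} to a varying subfield.

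The second part is a superrigidity theorem. Here $\overline K$ is an algebraic closure of $K$, regarded as an abstract field.

\begin{thm}\label{thm:super}
Let $\Gam<\SL_2(K)$ be a lattice with infinitely many orbits of maximal periodic circles of the same degree. Let $|\cdot|'$ be any absolute value on $\overline K$ such that $|\tr\gam|'>1$ for some $\gam\in\Gam$. Then there are a complete valued field $L$, extending $|\cdot|'$ on the field generated by the entries of $\Gam$, a continuous embedding $\tau:K\to L$, and $h\in\GL_2(L)$ such that
\[
\gam=\pm\, h\,\tau(\gam)\,h^{-1}\quad\text{in }\SL_2(L),\text{ for all }\gam\in\Gam.
\]
\end{thm}

We use the technique of \cite[\S3.3]{BFMS}, lifting periodic measures to a bundle and passing to a limit, and the normalizer argument of Bader and Furman \cite{BF}. Since $L$ need not be locally compact, the fiber of our bundle is a space of seminorms, as in \cite{BDL}. The main new point is in \S\ref{ssec:limit}. Each circle gives its own representation of $\Gam$, and these representations may diverge or collapse onto one another. We use the periodic measures themselves to select a scale at which they have a nondegenerate limit. No finite generation or integrability is needed.

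\section{Fixed notation}\label{sec:notation}

Write $K=\bF_q((\varpi))$ with $|\varpi|=1/q$. A closed subfield has the form $F=\bF((t))$ with $\bF\subset\bF_q$. Its valuation ring is $O_F$, and a \emph{ball} in $F$ is a set $z+aO_F$ with $a\in F^\times$. The extension $K/F$ is simple, so it has finitely many intermediate fields. The group $G_F^+$ is closed, normal and cocompact in $G_F$. Three distinct points lie on exactly one $F$-circle, and the cross-ratios of points on that circle determine $F$. Define elements of $G$ by
\[
u(s)z=z+s,\qquad v(s)z=\frac{z}{sz+1},\qquad a(\lambda)z=\lambda z,
\]
and put $U_F=u(F)$.

The vertices of the Bruhat--Tits tree of $G$ are the balls in $K$, and $o$ is the vertex $O_K$. The \emph{hull} of a circle is the union of the geodesics joining its points. The $F$-circles whose hull contains a given vertex form a compact subset of $G/G_F$. The $\Gam$-orbit of a periodic circle is closed and discrete in $G/G_F$, so only finitely many of its members have a given vertex in their hull.

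We use the following structure theorem \cite{Lub,Rag}. For every lattice $\Gam<G$ there is a $\Gam$-invariant family of pairwise disjoint horoballs, possibly empty, such that $\Gam$ acts cocompactly on the complement. The family consists of finitely many orbits, and the stabilizer of each horoball has a unipotent subgroup of finite index. In particular, $\Gam$ is generated by a finite set together with unipotent elements. Hence $\Gam\cap G^+$ has finite index in $\Gam$. Passing to a subgroup of finite index does not change the periodic circles, so we may lift to $\SL_2(K)$ when convenient.

Let $k\subset K$ be a dense global field and $O_k$ the ring of its elements that are integral away from the place induced by $K$. Let $B$ be a quaternion algebra over $k$ with an isomorphism $B\otimes_kK\cong M_2(K)$, and let $\cO\subset B$ be an $O_k$-order. The norm one group $\cO^1$ is a lattice in $\SL_2(K)$. A lattice is \emph{arithmetic} if, modulo the center, it is commensurable with such a group.

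\begin{lemma}\label{lem:dense}
Let $\Gam<\SL_2(K)$ be a lattice. There are finitely many elements of $[\Gam,\Gam]$ whose traces generate a dense subfield of $K$.
\end{lemma}

\begin{proof}
The group $[\Gam,\Gam]$ is absolutely irreducible, contains hyperbolic elements, and has limit set $\bP^1(K)$. Let $K_0$ be the closed subfield generated by its traces. Its $K_0$-span is a quaternion algebra, which splits because a hyperbolic element has eigenvalues in $K_0$. By the Skolem--Noether theorem, the limit set lies in a translate of $\bP^1(K_0)$. Thus $K_0=K$. The trace of one hyperbolic element already generates a closed subfield of finite index, so finitely many traces suffice.
\end{proof}

\section{Invariant measures and arithmeticity}

In this section we prove Theorem \ref{thm:equi}, and then deduce Theorem \ref{thm:main} from Theorem \ref{thm:super}. Put $X=\Gam\bs G$. For a periodic $E$-circle $D$, let
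\[
X_D=\{\Gam g: g\bP^1(E)\in\Gam D\}.
\]

\subsection{Ergodic measures}

\begin{prop}\label{prop:class}
Let $\mu$ be a $G_F^+$-invariant ergodic probability measure on $X$. Then either $\mu$ is $G^+$-invariant, or $\mu(X_D)=1$ for a periodic $E$-circle $D$ with $F\subset E\neq K$.
\end{prop}

\begin{proof}
Let $M$ be the stabilizer of $\mu$ and $E=\{s\in K:u(s)\in M\}$. This is a closed additive group containing $F$. Since $M$ contains $z\mapsto-1/z$, we also have $v(E)\subset M$.

We first show that $E$ is a field. For $s,t\in E$ and $\lambda\in F^\times$, the group $M$ contains $a(\lambda^{-2})u(-t)v(\lambda^2s)u(t)a(\lambda^2)$, which is the map
\[
z\mapsto z-\frac{s(\lambda^2z+t)^2}{1+\lambda^2s(\lambda^2z+t)}.
\]
Letting $\lambda\to0$ gives $st^2\in E$. Thus the ring $R=\{r\in K:rE\subset E\}\subset E$ contains the square of every element of $E$. It therefore contains a closed subfield of $K$, and so is a field. If $p$ is odd, then $2t=(t+1)^2-t^2-1$ shows that $E=R$. If $p=2$, then $E$ is an $R$-subspace lying between $R$ and its quadratic extension $R^{1/2}$, so it equals one of the two.

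Hence $M\supset G_E^+$, and $\mu$ is $U_E$-ergodic by the Mautner phenomenon. If $E=K$ we are done, so assume $E\ne K$. It suffices to find a $G_E$-orbit of positive measure. Indeed, such an orbit has full measure, and averaging over $G_E/G_E^+$ gives it a finite $G_E$-invariant measure. Suppose instead that every $G_E$-orbit is null.

Choose an $E$-linear projection $\pr:K\to E$ of norm one, with kernel $W$. Choose $X_1\subset X$ with $\mu(X_1)>0.9$ on which the averages over the subgroups $u(TO_E)$ converge uniformly to $\mu$ as $|T|\to\infty$. Let $X_2$ be the set of $x$ with $xv(c)\in X_1$ for more than half of all $c\in O_E$. Then $\mu(X_2)>0$, so there are pairs $x,y=xg$ in $X_2$ with $g\notin G_E$ arbitrarily close to $1$.

For such a pair put $f(c)=1/g(1/c)$. The map $\pr\circ f$ is an isometry of $O_E$, and so preserves Haar measure. Choose $c\in O_E$ such that $yv(c)$ and $xv(\pr f(c))$ both lie in $X_1$, and use these as our new pair. This replaces $g$ by $v(-\pr f(c))gv(c)$. We obtain a sequence of pairs $x,y=xg$ in $X_1$, whose index we suppress, with $g\to1$, $g\notin G_E$, and
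\[
g=v(c)u(b)a(\lambda),\qquad c\in W.
\]
Write $\lambda=\lambda_0+\lambda_1$ with $\lambda_0\in E$ and $\lambda_1\in W$.

Suppose that $c=\lambda_1=0$ for some pair. Then $b\notin E$ and $yu(s)=xu(\lambda s)g$ for $s\in E$. Since $x$ and $y$ are generic, $g\in M$. The commutator of $g$ with $a(r^2)$, for $r\in F^\times$ with $r^2\ne1$, then shows that $b\in E$, a contradiction.

Otherwise, choose $T\in E$ so that $\max(|\lambda_1T|,|cT^2|)$ is bounded above and away from zero. Then $|T|\to\infty$ and $cT\to0$. Along a subsequence, $\lambda_1Tz-cT^2z^2$ converges to a nonzero polynomial $P(z)$ with coefficients in $W$. Uniformly in $z\in O_E$, we have
\[
g(Tz)=\lambda_0Tz+P(z)+o(1),\qquad u(-g(Tz))\,g\,u(Tz)\to1.
\]
Therefore $yu(Tz)$ is a small right translate of $xu(\lambda_0Tz)u(P(z))$.

Consider the distribution of $(xu(\lambda_0Tz),z)$ on $X\times O_E$. Any limit is invariant under $U_E$ acting on the first factor, and has the ergodic measure $\mu$ as first marginal. It is therefore a product. Since $y$ is generic, we get
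\[
\mu=\int_{O_E}\mu\cdot u(P(z))\,dz.
\]
Each measure in the integral is $U_E$-invariant, so ergodicity gives $P(z)\in E$ for almost every $z$. As $P(z)\in W$ and $P\ne0$, this is a contradiction.
\end{proof}

\subsection{Limits of periodic measures}\label{ssec:limits}

Take the data of Theorem \ref{thm:equi}, and suppose $\mu_i\to\mu$. After passing to a subsequence, we can write $F_i=\bF((t_i))$ with $\bF$ and $|t_i|$ constant and $t_i\to t$. Put $F=\bF((t))$. Every element of $F$ is a limit of elements of $F_i$, so $\mu$ is $G_F^+$-invariant.

The next lemma replaces the polynomial behavior of unipotent orbits, which fails when $F_i\not\subset E$. For $z\in K$ and a circle $D$, let $\dist(z,D)$ be the distance from $z$ to $D\cap K$.

\begin{lemma}\label{lem:good}
Let $F\subset E\neq K$, let $\mathcal D$ be a compact set of $E$-circles, and put $\eta_i=\dist(t_i,E)$. There are $C,\alpha>0$ with the following property for all large $i$. If $D\in\mathcal D$ and $s=\sup_{z\in O_{F_i}}\min(1,\dist(z,D))$ is positive, then for $0<\eps<1$,
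\[
\vol\{z\in O_{F_i}:\dist(z,D)\le\eps s\}\le C(\eps+\eta_i)^\alpha\vol(O_{F_i}).
\]
\end{lemma}

\begin{proof}
Implied constants below depend only on $E$, $\mathcal D$ and $F$. Choose $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in a fixed compact subset of $\GL_2(K)$ taking $D$ to $\bP^1(E)$, and put
\[
Q(z)=(az+b)\wedge(cz+d)\in\textstyle\bigwedge^2_EK.
\]
This is an $E$-polynomial map of degree at most two with bounded coefficients. For vectors $(x,y)$ of norm comparable to $1$, the norm of $x\wedge y$ is comparable to the chordal distance from $x/y$ to $\bP^1(E)$. Hence $\|Q(z)\|\asymp\min(1,\dist(z,D))$ on $O_K$.

The images of $0,1,\infty,t_i$ under $z\mapsto t_i^2/(z-t_i^2)$ are four uniformly separated points of $O_{F_i}$ with cross-ratio $t_i$. When $s$ is small they lie within $s$ of four points of $D$, whose cross-ratio is in $E$. Thus $\eta_i=O(s)$.

Choose $e\in E$ with $|t_i-e|=\eta_i$. Write $z\in O_{F_i}$ as $\sum_{j=0}^{p-1}t_i^j\phi_j(t_i^p)$ with $\phi_j\in\bF[[T]]$, and put $y_j=\phi_j(e^p)$. These are measure-preserving coordinates with values in $\bF[[e^p]]\subset E$. Taylor expansion gives
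\[
z=\sum_je^jy_j+(t_i-e)\sum_jje^{j-1}y_j+O(\eta_i^2).
\]
So $Q(z)=P(y)+O(\eta_i^2)$, where $P$ is a polynomial of degree at most two in $p$ variables. Since $\eta_i=O(s)$ and $\eta_i\to0$, we have $\sup\|P\|\asymp s$ for large $i$. The set in the statement thus lies in the set where $\|P\|\le C'(\eps+\eta_i)\sup\|P\|$. The standard sublevel estimate for polynomials of bounded degree, which follows from Lagrange interpolation and Fubini's theorem (see \cite{KT}), finishes the proof.
\end{proof}

We will use the following form of mass transport. Suppose that each $x\in X$ is measurably assigned a countable family of balls $B\subset F_i$, each with marked subsets $B',B''\subset B$. Suppose that the data for $xu(z)$ are those for $x$ translated by $-z$. If always $\vol B'\le\beta\vol B''$, then
\begin{equation}\label{eq:transport}
\int\#\{B:0\in B'\}\,d\mu_i\le\beta\int\#\{B:0\in B''\}\,d\mu_i.
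\end{equation}
To see this, treat each radius separately and average over the subgroup of $U_{F_i}$ of that radius.

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Lift $\mu_i$ to a $\Gam$-invariant measure $\tilde\mu_i$ on $G$. By $G_{F_i}^+$-invariance, $g\infty$ avoids any given countable set for $\tilde\mu_i$-almost every $g$.

We first show that no mass escapes. Let $\mathfrak h$ be one of the horoballs of \S\ref{sec:notation}. For almost every $g$, the horoball $g^{-1}\mathfrak h$ is centered at some $\xi\in K$. The depth of $gu(z)o$ in $\mathfrak h$ is then a constant minus $2\log_q\max(|z-\xi|,1)$. The set $B$ of $z\in F_i$ with depth at least $0$ is empty or a ball. The subset $B'$ with depth at least $R$ has relative volume $O(q^{-R/2d})$, where $d=[K:F_i]$. The horoballs are disjoint, so \eqref{eq:transport} with $B''=B$ bounds the $\mu_i$-measure of the points of depth at least $R$ by $O(q^{-R/2d})$. Thus $\mu$ is a probability measure.

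There are countably many periodic $E$-circles with $E\supset F$, since each contains three fixed points of hyperbolic elements of $\Gam$. By Proposition \ref{prop:class}, it remains to prove that $\mu(X_D)=0$ for each such circle $D$. By maximality, $C_i$ lies in a translate of $D$ for at most one $i$, and we discard this index.

Fix $g$ in the support of $\tilde\mu_i$, and $D'\in\Gam D$. A \emph{block} is a ball $B\subset F_i$ of radius at least $1$ that is maximal with the property that $\dist(\cdot,g^{-1}D')<1$ on $B$. We claim that for almost every $g$ this inequality does not hold on all of $F_i$. If it does, then $g^{-1}D'$ contains $\infty$, and $F_i$ lies within distance $1$ of some line $bE$. Writing $x\in F_i$ as $xy/y$ with $y\in F_i$ large, we see that $F_i\subset E$. Since $g\bP^1(F_i)\not\subset D'$, these two circles share at most two points, and $g\infty$ is one of them. This confines $g\infty$ to a countable set and proves the claim.

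Let $N(\Gam g)$ be the number of circles in $\Gam D$ whose hull contains $go$. It is finite and locally constant. If $z$ lies in a block for $D'$, then $g^{-1}D'$ meets the open unit discs about $z$ and $z+1$. So $gu(z)o$ lies in the hull of $D'$, and $z$ lies in at most $N(\Gam gu(z))$ blocks.

For a block $B$, let $B'$ be the subset where $\dist(\cdot,g^{-1}D')\le\eps$. Rescale the smallest ball strictly containing $B$ to $O_{F_i}$ by an affine map over $F_i$. The hull of the rescaled circle passes within a bounded distance of $o$. Lemma \ref{lem:good} and the maximality of $B$ therefore give
\[
\vol B'\le\beta_i\vol B,\qquad\beta_i=C(\eps+\eta_i)^\alpha.
\]
Fix $n$, let $B''=\{z\in B:N(\Gam gu(z))\le n\}$, and call $B$ \emph{good} if $\vol B''\ge\frac12\vol B$. By the maximal inequality, $0$ lies in a block that is not good with probability at most $2\mu_i\{N>n\}$. By \eqref{eq:transport}, $0$ lies in $B'$ for a good block with probability at most $2n\beta_i$.

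There is a neighborhood of $X_D$, depending only on $\eps$, at almost every point of which $0\in B'$ for some block once $i$ is large. Letting $i\to\infty$ gives
\[
\mu(X_D)\le2\mu\{N>n\}+2nC\eps^\alpha.
\]
Now let $\eps\to0$, and then $n\to\infty$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}

We assume Theorem \ref{thm:super} and follow Margulis's route from superrigidity to arithmeticity \cite[Ch.~IX]{Margulis}. Lift a subgroup of finite index to a lattice $\Gam<\SL_2(K)$. Let $\Gam^*$ be the intersection of the kernels of all homomorphisms $\Gam\to\{\pm1\}\subset K^\times$. It has finite index, since $\Gam$ is generated by a finite set and elements of order $p$. Let $k$ be the field generated by the traces of $\Gam^*$.

Suppose that $|\cdot|'$ is an absolute value on $k$ for which some trace is greater than $1$. Extend it to $\overline K$ and apply Theorem \ref{thm:super}. The sign there is a character of $\Gam$, so $\tau$ agrees on $k$ with the inclusion $k\subset L$. Since $\tau$ is continuous, we conclude:
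\begin{equation}\label{eq:place}
|\cdot|'\text{ is equivalent to the restriction of }|\cdot|\text{ to }k.
\end{equation}

Let $x$ be the trace of a hyperbolic element of $\Gam^*$. By \eqref{eq:place}, the infinite place of $\bF_p(x)$ has only one extension to $k$. Thus $k$ is algebraic over $\bF_p(x)$, as a further transcendental element could be made either large or small. For each finite subextension $k'$, uniqueness of the place gives
\[
[k':\bF_p(x)]=[k'_\infty:\bF_p((1/x))]\le[K:\bF_p((1/x))].
\]
Hence $k$ is a global field. It is dense in $K$ by Lemma \ref{lem:dense}, and all traces lie in $O_k$ by \eqref{eq:place}.

Choose a $K$-basis of $M_2(K)$ consisting of elements of $\Gam^*$. Every element of $\Gam^*$ is an $O_k$-combination of the dual basis for the trace form. So the $k$-span of $\Gam^*$ is a quaternion algebra and its $O_k$-span is an order $\cO$. The discrete group $\cO^1$ contains the lattice $\Gam^*$, necessarily with finite index. \qed

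\section{Proof of Theorem \ref{thm:super}}

In \S\S\ref{ssec:maps}--\ref{ssec:extend} we fix a closed subfield $F$ and a lattice $\Gam$ in $S=\SL_2(K)$, and put $H=\SL_2(F)$. We write $U$ and $A$ for the upper unipotent and diagonal subgroups of $S$, $U_F$ and $A_F$ for their intersections with $H$, and $w\in H$ for a Weyl element. Let $L$ be a complete, algebraically closed valued field of characteristic $p$ with a countable dense subset. Let $\rho:\Gam\to\SL_2(L)$ be a representation that has no finite orbit on $\bP^1(L)$ and has a trace of absolute value greater than $1$.

A \emph{$\Gam$-map} is a measurable map on $S$, defined almost everywhere, that is equivariant for the left action of $\Gam$. Invariance under a subgroup of $S$ refers to right translation. We use metric ergodicity \cite[Cor.~6.7]{BG}:

\smallskip\noindent
(ME) \emph{If $\Gam$ acts isometrically on a separable metric space $Y$, then a $\Gam$-map $S\to Y$ that is invariant under a noncompact closed subgroup is constant.}

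\smallskip\noindent
In particular, every such subgroup acts ergodically on $\Gam\bs S$.

\subsection{From measures to measurable maps}\label{ssec:maps}

For a finite dimensional $L$-vector space $V$, let $\Sigma(V)$ be the space of homothety classes of nonzero ultrametric seminorms on $V^*$. A point of $\Sigma(V)$ amounts to a nonzero subspace $W\subset V$ together with a homothety class of norms on $W$. The points with $\dim W=1$ form $\bP(V)$, and those with $W=V$ form a set $I(V)$. We use the following facts from \cite[\S5]{BDL}. The space $\Sigma(V)$ is compact and metrizable, and $W$ depends measurably on the point. The set $I(V)$ has a separable $\PGL(V)$-invariant metric, for which a subgroup has bounded orbits only if it is bounded.

Suppose that $\Gam$ acts on $V$ with unbounded image in $\PGL(V)$. Then there is no $\Gam$-map $S\to\Prob(I(V))$ invariant under $U_F$ or under $A_F$. Indeed, (ME) for the Prokhorov metric would give a $\Gam$-invariant probability measure on $I(V)$, and hence a bounded orbit.

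\begin{lemma}\label{lem:boundary}
Suppose that a $U_F$-invariant $\Gam$-map $S\to\Prob(\bP^1(L))$ exists. Then it is unique, and has the form $g\mapsto\delta_{\phi(g)}$. The map $\phi$ is $AU$-invariant, and $\phi(gw)\ne\phi(g)$ almost everywhere. Consequently there is no $H$-invariant $\Gam$-map $S\to\Prob(\Sigma(L^2))$.
\end{lemma}

\begin{proof}
The group $\PGL_2(L)$ is simply transitive on triples of distinct points of $\bP^1(L)$, so these triples map equivariantly to $I(L^2)$. A measure with at least three points in its support thus gives a measure on $I(L^2)$. It follows that every $\Gam$-map to $\Prob(\bP^1(L))$ invariant under $U_F$ or $A_F$ has support of size at most two.

An average of $U_F$-invariant $\Gam$-maps is another one. So there is one whose support $\Xi(g)$ contains the support of any other almost everywhere. The group $A_FU$ normalizes $U_F$, so $\Xi$ is $A_FU$-invariant. Suppose that $\Xi$ has two points. Then $\Xi(gw)=\Xi(g)$, because their union is the support of an $A_F$-invariant $\Gam$-map. As $U$ and $w$ generate $S$, the map $\Xi$ is constant. This gives a finite orbit of $\rho(\Gam)$, a contradiction.

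So $\Xi=\{\phi\}$, and $\phi$ is $U$-invariant. Its translates by $A$ are also $U$-invariant, and hence equal $\phi$. The set where $\phi(gw)=\phi(g)$ is $A$-invariant, so it is null or conull. It cannot be conull, since $\phi$ is not constant. The last assertion follows because $w\in H$ and $\Sigma(L^2)=\bP^1(L)\sqcup I(L^2)$.
\end{proof}

Let $\fg=M_2(L)/L$, the matrices modulo scalars. Let $\cA$ be one of the two algebras
\[
M_2(L),\qquad L\oplus\fg\quad\text{with }\fg^2=0.
\]
Then $J=\cA^\times/L^\times$ is $\PGL_2(L)$ or the additive group $\fg$, respectively. In both cases a nontrivial element of $J$ is represented by a nonscalar matrix, and has one or two eigenlines. The group $\Gam$ acts on $\cA$ by conjugation through $\rho$. Given a cocycle $\kappa:\Gam\to\cA^\times$ for this action, we consider the linear action
\begin{equation}\label{eq:action}
\gam\cdot y=\kappa(\gam)\,\bigl(\rho(\gam)y\rho(\gam)^{-1}\bigr).
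\end{equation}

\begin{prop}\label{prop:graph}
Every $H$-invariant $\Gam$-map $\theta:S\to\Prob(\Sigma(\cA))$ has the form $\theta(g)=\delta_{\Psi(g)}$, with $\Psi(g)\in J\subset\bP(\cA)$.
\end{prop}

\begin{proof}
By ergodicity, the $\theta(g)$-measure of a $\Gam$-invariant Borel set is constant. This constant is zero if the set maps equivariantly to $\Prob(\Sigma(L^2))$, or to $I(V)$ for a projectively unbounded representation $V$. We go through the possible subspaces $W\subset\cA$. Each representation $V$ below is projectively unbounded, since some element of $\Gam$ acts on it with eigenvalues of different absolute values.

Let $\cA=M_2(L)$. If $W$ is a line spanned by a singular matrix, take its kernel. If $\dim W=2$ and $\det|_W\ne0$, take the kernels of the one or two singular lines in $W$. If $\dim W=2$ and $\det|_W=0$, the elements of $W$ have a common kernel or a common image. In the first case take the kernel. In the second, $W$ is identified with $(L^2)^*$ up to scale, and we take the norm class. If $\dim W=3$, write $W=\{y:\tr(y_0y)=0\}$. If $y_0$ is singular, take its image. Otherwise $y\mapsto y_0y$ carries the norm class to the space of matrices of trace zero. If $\dim W=4$, take the norm class on $\cA$.

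Let $\cA=L\oplus\fg$ and put $W_0=W\cap\fg$. If $\dim W_0=1$, take the eigenlines of a generator. If $\dim W_0=2$, write $W_0=\{y:\tr(y_0y)=0\}$ with $\tr y_0=0$, and take the eigenlines of $y_0$ unless it is scalar. If $y_0$ is scalar, which requires $p=2$, or if $\dim W_0=3$, then $W_0$ is a fixed $\Gam$-invariant space and we take the induced norm class on it.

The only remaining possibility is that $W$ is a line spanned by a unit. So $\theta(g)$ is carried by $J$. For distinct $\psi,\psi'\in J$, the eigenlines of $\psi^{-1}\psi'$ depend equivariantly on the pair. By Lemma \ref{lem:boundary}, $\theta(g)\times\theta(g)$ is carried by the diagonal.
\end{proof}

\subsection{From measurable maps to field embeddings}\label{ssec:extend}

\begin{prop}\label{prop:extend}
Suppose that there is a nonconstant $H$-invariant $\Gam$-map $\Psi:S\to J$ for an action \eqref{eq:action}. Then there are a continuous embedding $\tau:K\to L$ and $h\in\GL_2(L)$ with $\rho(\gam)=\pm h\tau(\gam)h^{-1}$ for all $\gam\in\Gam$.
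\end{prop}

\begin{proof}
As $H$ and $U$ generate $S$, there is $u\in U$ such that $c(g)=\Psi(g)^{-1}\Psi(gu)$ is not almost everywhere trivial. This is a $U_F$-invariant $\Gam$-map for the conjugation action, so it is almost everywhere nontrivial. By Lemma \ref{lem:boundary}, $c(g)$ has the single eigenline $\phi(g)$. Thus it is represented by $1+n(g)$ for a unique nonzero nilpotent matrix $n(g)$.

Any two $U_F$-invariant $\Gam$-maps to the nonzero nilpotent matrices have kernel $\phi$. They are therefore proportional, and the ratio is constant by ergodicity. So right translation by $U$ multiplies $n$ by a character of $U$. This character is trivial, since $U$ has exponent $p$ and $L$ has characteristic $p$. Now $n$ is $U$-invariant, and the same argument shows that $A$ acts on it by a measurable character. Identifying $S/U$ with $K^2\smallsetminus\{0\}$, we have
\[
n(\lambda v)=\alpha(\lambda)n(v)
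\]
for a measurable homomorphism $\alpha:K^\times\to L^\times$.

The function $\tr(n(v)n(v'))$ on pairs with $\det(v,v')=1$ is an $A$-invariant function on $\Gam\bs S$. So it is constant, and it is nonzero because $\phi(gw)\ne\phi(g)$. Write $n(v)=\det(x,\cdot)\,x$, where $x\in L^2$ spans $\phi(v)$, and similarly write $x'$ for $v'$. Then $\tr(n(v)n(v'))=-\det(x,x')^2$. Hence, for a constant $c_0\neq0$ and almost all $v,v'$,
\[
\det(x,x')^2=c_0\,\alpha(\det(v,v')).
\]

View $\phi$ as a map $\bP^1(K)\to\bP^1(L)$. Let $\lambda$ be the cross-ratio of four generic points and $\lambda'$ that of their images. Applying the last equation to two orderings of the points gives
\[
(\lambda')^2=\alpha(\lambda),\qquad(1-\lambda')^2=\alpha(1-\lambda).
\]
In every characteristic these equations determine $\lambda'$. So $\lambda'=\tau(\lambda)$ for a measurable function $\tau$, and $\tau(1-\lambda)=1-\tau(\lambda)$ almost everywhere.

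The cocycle identity for cross-ratios of five points shows that $\tau$ is multiplicative almost everywhere. It therefore agrees almost everywhere with a continuous homomorphism $K^\times\to L^\times$. Setting $\tau(0)=0$, we get $\tau(x-y)=\tau(x)\tau(1-y/x)=\tau(x)-\tau(y)$. Thus $\tau$ is a continuous field embedding. Fixing three generic points shows that $\phi=h\circ\tau$ almost everywhere for some $h\in\PGL_2(L)$. Equivariance of $\phi$ completes the proof.
\end{proof}

\subsection{Constructing the invariant map}\label{ssec:limit}

We now prove Theorem \ref{thm:super}. Choose maximal periodic circles $C_i=g_i\bP^1(F_i)$ of the same degree in distinct orbits, with $F_i=\bF((t_i))$ and $F=\bF((t))$ as in \S\ref{ssec:limits}. The image of $\Gam$ lies in $G^+$, so the orbit of $\Gam g_i$ under $G_{F_i}\cap G^+$ carries an invariant probability measure $\mu_i$. Pass to a subsequence along which $g_iG^+$ converges in the compact group $G/G^+$. After conjugating $\Gam$, the limit is the trivial coset. By Theorem \ref{thm:equi}, the lifts $\tilde\mu_i$ converge to a Haar measure $m$ on $G^+$. Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$.

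Let $Z$ be a compact metrizable space, and let $x_i:\Gam g_iG_{F_i}\to Z$ be right $G_{F_i}$-invariant maps. Push $\tilde\mu_i$ forward to the graph of $x_i$ and take the $\omega$-limit. This is an $H$-invariant measure on $G\times Z$ that projects to $m$. If it is also $\Gam$-invariant, disintegration gives an $H$-invariant $\Gam$-map $S\to\Prob(Z)$. We call this the \emph{limit} of the $x_i$.

Let $\partial=d/d\varpi$. If $\partial t_i=0$, then $\partial$ vanishes on $F_i$. If $\partial t_i\ne0$, then $K/F_i$ is separable, and we choose an $F_i$-embedding $\sigma_i:K\to\overline K$ other than the inclusion. We may assume that the same alternative holds for all $i$. Choose a countable algebraically closed subfield of $\overline K$ containing the entries of the conjugating matrix, of $\Gam$ and of representatives of the $g_i$, together with their images under $\partial$ or under the $\sigma_i$. Let $L$ be its completion for $|\cdot|'$, and let $\rho:\Gam\to\SL_2(L)$ be the inclusion. As $\Gam$ is not virtually solvable, $\rho$ satisfies our standing assumptions.

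\subsubsection*{The inseparable case}
Take $\cA=L\oplus\fg$ and $\kappa(\gam)=1+\partial(\gam)\gam^{-1}$. The maps $x_i(g)=1+\partial(g)g^{-1}\in J$ are well defined, $G_{F_i}$-invariant and $\Gam$-equivariant. By Proposition \ref{prop:graph}, their limit is an $H$-invariant $\Gam$-map $\Psi:S\to J$.

If $\Psi$ is constant, there is a matrix $Y$ with $\partial\gam=Y\gam-\gam Y+\chi(\gam)\gam$ for all $\gam$, where $\chi:\Gam\to L$ is an additive character. Then $\partial(\tr\gam)=0$ on $[\Gam,\Gam]$, contrary to Lemma \ref{lem:dense}. So Proposition \ref{prop:extend} applies, and the theorem holds in this case.

\subsubsection*{The separable case}
Put $\rho_i(\gam)=\sigma_i(\gam)$ and $\Psi_i(g)=\sigma_i(g)g^{-1}\in\PGL_2(L)$. The map $\Psi_i$ is $G_{F_i}$-invariant, and
\[
\Psi_i(\gam g)=\rho_i(\gam)\Psi_i(g)\rho(\gam)^{-1}.
\]
For $y\in\PGL_2(L)$, represented in $\SL_2(L)$, let $\Delta(y)=\min_{\lambda\in L}\|y-\lambda\|$, using the maximum norm on matrices. Then $\Delta$ vanishes only at $1$, and
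\begin{gather*}
\Delta(y^{-1})=\Delta(y),\qquad\Delta(hyh^{-1})\le\|h\|^2\Delta(y)\quad(h\in\SL_2(L)),\\
\Delta(yy')\le\max\bigl(\Delta(y),\Delta(y'),\Delta(y)\Delta(y')\bigr).
\end{gather*}
Let $B(z,s)=\{y:\Delta(z^{-1}y)\le s\}$ and $\Omega=\PGL_2(O_K)$. The \emph{$i$-mass} of $B(z,s)$ is $\tilde\mu_i(\Omega\cap\Psi_i^{-1}B(z,s))$.

\medskip\noindent\emph{Step 1. There are $R>0$ and $0<c<m(\Omega)$ such that, for $\omega$-almost all $i$, some ball of radius $R$ has $i$-mass at least $c$.}

Suppose not. Let $Z=\Sigma(L^2)^\Gam$, with action $(\gam x)(\delta)=\rho(\gam)x(\gam^{-1}\delta)$. Define equivariant maps by
\[
x_i(g)(\delta)=\Psi_i(g)^{-1}\rho_i(\delta)\infty.
\]
Fix $\delta_1,\delta_2,\delta_3\in\Gam$ and $\eps>0$. If the three points $x_i(g)(\delta_j)$ are $\eps$-separated in the chordal metric, then $\Psi_i(g)\in B(z_i,R(\eps))$. Here $z_i$ takes $0,1,\infty$ to the points $\rho_i(\delta_j)\infty$, and $R(\eps)$ depends only on $\eps$. By assumption, the measure of such $g\in\Omega$ tends to $0$ along $\omega$.

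Over $\Omega$, and hence everywhere by ergodicity, the limit of the $x_i$ is therefore carried by families that take at most two values. Sending such a family to the uniform measure on its values gives an $H$-invariant $\Gam$-map to $\Prob(\Sigma(L^2))$. This contradicts Lemma \ref{lem:boundary}.

\medskip
Let $s_i\le R$ be the infimum of the radii of balls with $i$-mass at least $c$. Choose $z_i$ so that $B(z_i,2s_i)$ has $i$-mass at least $c$. This is possible even if $s_i=0$, since $\Psi_i$ takes finitely many values on $\Omega$.

Call two sequences $(y_i),(y_i')$ in $\PGL_2(L)$ \emph{equivalent} if there is $r$ with $\Delta(y_i^{-1}y_i')\le rs_i$ for $\omega$-almost all $i$. The $s_i$ are bounded, so this is an equivalence relation. It is preserved by the action $\gam\cdot(y_i)=(\rho_i(\gam)y_i\rho(\gam)^{-1})$. Let $\Gam_0$ be the stabilizer of the class of $(z_i)$.

\medskip\noindent\emph{Step 2. The group $\Gam_0$ has finite index in $\Gam$.}

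For a class $b\in\Gam/\Gam_0$, represented by $(y_i)$, let
\[
m_b=\lim_{r\to\infty}\ \lim_\omega\ \tilde\mu_i\big|_{\Psi_i^{-1}B(y_i,rs_i)}.
\]
This measure depends only on $b$, is $H$-invariant, and satisfies $\gam_*m_b=m_{\gam b}$. It is nonzero by the choice of $z_i$. For fixed $r$, the balls belonging to two different classes are disjoint for $\omega$-almost all $i$, so $\sum_bm_b\le m$. The densities $dm_b/dm$ thus form a nonzero $H$-invariant $\Gam$-map $S\to\ell^1(\Gam/\Gam_0)$. By (ME) it is constant, and so $\Gam/\Gam_0$ is finite.

\medskip\noindent\emph{Step 3. We have $s_i>0$ for $\omega$-almost all $i$.}

Otherwise each $\gam\in\Gam_0$ satisfies $\sigma_i(\gam)=\pm z_i\gam z_i^{-1}$ for $\omega$-almost all $i$, and the sign is positive on $[\Gam_0,\Gam_0]$. So some $\sigma_i$ fixes the finitely many traces given by Lemma \ref{lem:dense} for $\Gam_0$. The elements of $K$ fixed by $\sigma_i$ form a field containing $F_i$, which is closed. Hence $\sigma_i$ is the inclusion, a contradiction.

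\medskip\noindent\emph{Step 4. Passing to the limit at scale $s_i$.}

Replace $\Psi_i$ by $z_i^{-1}\Psi_i$ and $\rho_i$ by $z_i^{-1}\rho_iz_i$. For $\gam\in\Gam_0$, the matrices $\kappa_i(\gam)=\rho_i(\gam)\rho(\gam)^{-1}$ now satisfy $\Delta(\kappa_i(\gam))=O(s_i)$ along $\omega$. If $\lim_\omega s_i>0$, put $\epsilon_i=1$. Otherwise choose $\epsilon_i\in L$ with $s_i\le|\epsilon_i|\le2s_i$. Use the basis
\[
1,\quad\epsilon_ie_{11},\quad\epsilon_ie_{12},\quad\epsilon_ie_{21}
\]
of $M_2(L)$. In this basis the structure constants are bounded. For each $\gam\in\Gam_0$, so are the coordinates of $\kappa_i(\gam)^{\pm1}$ and the matrix of conjugation by $\rho(\gam)$.

Let $L^\omega$ be the ring of bounded sequences in $L$ modulo those that tend to $0$ along $\omega$. It is a complete, algebraically closed valued field containing $L$. Choose a countable algebraically closed subfield $L_0\subset L^\omega$ containing a dense subset of $L$, the entries of $\rho(\Gam)$, and the limits of the coordinates of all $\kappa_i(\gam)$. Let $L'$ be its closure.

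The limiting structure constants define an algebra $\cA$ over $L'$. It is $M_2(L')$ if $\epsilon_i=1$, and $L'\oplus M_2(L')/L'$ with square-zero ideal if $\epsilon_i\to0$. The $\kappa_i$ converge to a cocycle $\kappa:\Gam_0\to\cA^\times$, and the linear actions $y\mapsto\rho_i(\gam)y\rho(\gam)^{-1}$ converge to \eqref{eq:action}.

Let $w_i(g)\in L^4$ be the coordinate vector of $\Psi_i(g)$, scaled to have norm $1$. For each linear form $\ell$ on $\cA$ with coefficients in $L_0$, choose a bounded representing sequence $\ell_i$. Put
\[
x_i(g)=\bigl(|\ell_i(w_i(g))|\bigr)_\ell,
\]
a point in a countable product of compact intervals. Each seminorm axiom holds for $x_i(g)$ up to an error that tends to $0$ along $\omega$, uniformly in $g$. The same is true of equivariance up to scale under each $\gam\in\Gam_0$. The maximum over the four coordinate forms is $1$. So the limit of the $x_i$ is an $H$-invariant $\Gam_0$-map $S\to\Prob(\Sigma(\cA))$. By Proposition \ref{prop:graph}, applied to $\Gam_0$ and $L'$, it is given by a map $\Psi:S\to J$.

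Suppose that $\Psi$ is constant, with value $y\in\cA^\times$. Represent $y$ by matrices $y_i$ such that $y_i^{\pm1}$ have bounded coordinates. The projective distance between $w_i(g)$ and the coordinate vector of $y_i$ then tends to $0$ in measure on $\Omega$, along $\omega$. Therefore $\Delta(y_i^{-1}\Psi_i(g))/|\epsilon_i|$ tends to $0$ in measure. Since $|\epsilon_i|=O(s_i)$, the $i$-mass of $B(y_i,s_i/2)$ tends to $m(\Omega)>c$. This contradicts the definition of $s_i$.

Thus $\Psi$ is not constant. Proposition \ref{prop:extend} gives $\tau:K\to L'$ and $h$ such that $\rho=h\tau h^{-1}$ in $\PGL_2(L')$ on $\Gam_0$. Let $\Gam_1\subset\Gam_0$ be normal of finite index in $\Gam$. For each $\gam\in\Gam$, the element $\rho(\gam)^{-1}h\tau(\gam)h^{-1}$ centralizes $\rho(\Gam_1)$ in $\PGL_2(L')$. It is trivial, since $\rho(\Gam_1)$ has no finite orbit on $\bP^1(L')$. This proves the theorem. \qed

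\section{Theorem \ref{thm:example}, Corollary \ref{cor:frob} and final remarks}

\subsection{The proof of Theorem \ref{thm:example}}

We use an instance of Lubotzky's free product construction \cite{Lub}. For each $c\in\bP^1(\bF_q)$ choose $g_c\in\SL_2(\bF_q)$ with $g_c\infty=c$, taking $g_\infty=1$ and $g_0=w$. Given an additive subgroup $\Lambda$ with $K=O_K\oplus\Lambda$, let $\Gam_\Lambda<G$ be generated by the groups $U_c=g_cu(\Lambda)g_c^{-1}$.

This group is a lattice. A nontrivial element of $U_c$ maps the complement of the branch at $o$ in direction $c$ into that branch. By ping-pong, the stabilizer of $o$ is trivial, so $\Gam_\Lambda$ is discrete. Next consider the horoball centered at $c$ whose boundary passes through $o$. The group $U_c$ is transitive on each horosphere in it. The union of the translates of these $q+1$ horoballs contains all neighbors of each of its vertices, so it is the whole tree. Every vertex is therefore equivalent to one on a ray from $o$ to some $c$. The vertex at distance $n$ on such a ray has a stabilizer of order at least $q^n$, so the covolume is finite.

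Write $K=\bF_q((1/T))$. Choose $\theta\in K$ transcendental over $\bF_q(T)$ with $|\theta|=|T|$, and put
\[
\Lambda=\bF_q\,\theta\oplus T^2\bF_q[T].
\]
The lift of $\Gam_\Lambda$ contains elements with the algebraically independent traces $2+T^4$ and $2+\theta T^2$. The traces of their positive powers are also algebraically independent. So no subgroup of finite index has its traces in a global field, and $\Gam_\Lambda$ is not arithmetic.

Let $f\in T^2\bF_q[T]$ be monic of prime degree $\ell$, and put $F=\bF_q((1/f))$. The group $\Lambda\cap F$ contains $f\bF_q[f]$, which is a complement to $O_F$ in $F$, so the two groups are equal. The construction above, carried out over $F$, shows that $\Gam_\Lambda$ contains a lattice of $G_F$. Hence $\bP^1(F)$ is periodic. It is maximal because $[K:F]=\ell$ is prime. The group $\Lambda\cap F$ determines $f$, so the $q^{\ell-2}$ choices of $f$ give different fields, and thus circles in different orbits. \qed

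\subsection{The proof of Corollary \ref{cor:frob}}

Since $[K:K^p]=p$ is prime, every periodic $K^p$-circle is maximal. One implication therefore follows from Theorem \ref{thm:main}.

Conversely, let $\Gam$ be arithmetic, with $k$, $B$ and $\cO$ as in \S\ref{sec:notation}. Transport $B$ by the Frobenius isomorphism $k\to k^p$ to a quaternion algebra $B'$ over $k^p$. It splits over $K^p$. Frobenius acts on $\Br(k)$ as multiplication by $p$, and $p$ is odd, so $B'\otimes_{k^p}k\cong B$. The norm one group of the order $\cO\cap B'$ is a lattice in a conjugate of $\SL_2(K^p)$. This gives one periodic $K^p$-circle. Its translates under $B^\times$ are periodic, since $B^\times$ commensurates $\Gam$, and they are dense in $G/G_{K^p}$. A finite union of orbits of periodic circles is closed and discrete, so there are infinitely many orbits. \qed

\subsection{Final remarks and questions}

The circles in Theorem \ref{thm:example} all pass through the cusps of the lattice, and the construction depends on this.

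\begin{qtn}
Can a uniform nonarithmetic lattice in $\PGL_2(K)$ have infinitely many orbits of maximal periodic circles?
\end{qtn}

Our arguments use the projective line throughout, and we have not treated the other groups of rank one.

\begin{qtn}
Does Theorem \ref{thm:main} extend to $\SL_2$ over a division algebra, and to unitary groups of rank one, in positive characteristic?
\end{qtn}

\end{document}
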